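\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\conv}{conv}

\title[Parabolic Lipschitz images in Heisenberg groups]{Rectifiability and tangents of parabolic Lipschitz images in Heisenberg groups}
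\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lipschitz image of a subset of the parabolic plane in the first Heisenberg group is covered, up to a null set, by countably many intrinsic Lipschitz graphs. This answers a question of Di Donato, F\"assler, and Orponen. The graphs can be chosen bilipschitz equivalent to the parabolic plane, and a quantitative form of the result shows that Rickman rugs have big pieces of such graphs, which answers a question of Orponen. The same statements hold for maps from the parabolic space $\R^n\times\R$ into $\He^n$. Although these maps may be nowhere differentiable, we show that they have a weakly continuous Jacobian, which controls their blow-ups. Packing estimates then let us work on arbitrary subsets of the domain, and show that compact Lipschitz and Sobolev images have a unique tangent set at almost every point.
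\end{abstract}

\maketitle

\section{Introduction}

In Euclidean space, rectifiable sets can be defined using either Lipschitz images or Lipschitz graphs. The passage from images to graphs rests on Rademacher's theorem, and it has been refined in several ways. Jones \cite{Jones} proved that a Lipschitz map on a cube splits into boundedly many bilipschitz pieces and a remainder with small image; see also \cite{Schul}. Badger, Krandel, and Vellis \cite{BKV} proved that the entire image of a Lipschitz or supercritical Sobolev map has a true tangent plane, and not merely an approximate one, almost everywhere. For maps between Carnot groups, Pansu's theorem \cite{Pansu} replaces Rademacher's, and it leads to an area formula \cite{Magnani}.

We prove results of this kind in a setting where almost everywhere differentiability is false. The Heisenberg group $\He^n$ is $\R^{2n}\times\R$, with points $(z,t)=(x,y,t)$, the product
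\[ (z,t)\cdot(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad \omega(z,z')=x\cdot y'-y\cdot x', \]
and the metric $d(w,w')=\|w^{-1}w'\|$, where $\|(z,t)\|=\max\{|z|,|t|^{1/2}\}$. The abelian subgroup $\W=\{x=0\}$ is the \emph{parabolic space}. We write its points as $(y,t)$. Its Hausdorff dimension is
\[ N:=n+2. \]
A set in $\He^n$ is \emph{LI rectifiable} if $\Haus^N$-almost all of it is covered by countably many Lipschitz images of subsets of $\W$. When $n=1$, this is the notion of rectifiable surface studied by Pauls \cite{Pauls} and by Cole and Pauls \cite{CP}.

The competing notion uses the intrinsic Lipschitz graphs of Franchi, Serapioni, and Serra Cassano \cite{FSSC}. Let $\Pi(x,y,t)=(y,t+\frac12x\cdot y)$ be the vertical projection onto $\W$. A set $\Gamma$ is an \emph{intrinsic $M$-Lipschitz graph over $\W$} if $\Pi$ maps it bijectively onto $\W$ and
\[ |x(w^{-1}w')|\le M\|\Pi(w^{-1}w')\|\quad\text{for all }w,w'\in\Gamma. \]
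Following Orponen \cite{Orponen}, we call $\Gamma$ an \emph{intrinsic $M$-bilipschitz graph over $\W$} if it is also an $M$-bilipschitz image of $\W$. When the words ``over $\W$'' are omitted, we allow rotated copies of such sets.

Di Donato, F\"assler, and Orponen \cite[Section 1]{DFO} asked whether Lipschitz, or even bilipschitz, images of subsets of vertical hyperplanes are rectifiable by intrinsic Lipschitz graphs. The difficulty lies in $\He^1$, where a vertical plane is not a Carnot group, and its bilipschitz self-maps can be nowhere differentiable (Example \ref{ex:shear}). Our first theorem gives a positive answer. The remaining vertical subgroups of codimension at most $n$ are covered by standard arguments; see Corollary \ref{cor:all}.

\begin{theorem}\label{thm:rect}
Let $E\subset\W$ and let $f:E\to\He^n$ be Lipschitz. Then $E=Z\cup\bigcup_{i=1}^\infty E_i$, where $\Haus^N(f(Z))=0$ and each $f|_{E_i}$ extends to a bilipschitz map from $\W$ onto an intrinsic Lipschitz graph. In particular, a set is LI rectifiable if and only if $\Haus^N$-almost all of it is covered by countably many intrinsic bilipschitz graphs.
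\end{theorem}

Our second theorem is the analogue of \cite[Theorem 1.1]{BKV}. Let $\delta_r(z,t)=(rz,r^2t)$. For a closed set $X\subset\He^n$ and $w\in X$, let $\Tan(X,w)$ be the collection of Attouch-Wets limits of $\delta_{1/r_j}(w^{-1}X)$ along sequences $r_j\to0$. This convergence and the Haj{\l}asz-Sobolev class $M^{1,\beta}$ are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:tan}
Let $f:E\to\He^n$. Assume either that $E\subset\W$ is compact and $f$ is Lipschitz, or that $E=[0,1]^{n+1}\subset \W$ and $f$ is a continuous map in $M^{1,\beta}$ with $N<\beta<\infty$. Then for $\Haus^N$-a.e.\ $w\in f(E)$ there is a rotated copy $\V_w$ of $\W$ such that $\Tan(f(E),w)=\{\V_w\}$.
\end{theorem}

The next result is a quantitative counterpart of Theorem \ref{thm:rect}, modelled on the theorem of Jones. We write $|A|$ for the outer Lebesgue measure of $A\subset\W$.

\begin{theorem}\label{thm:quant}
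For every $\epsilon>0$ there is $M=M(n,\epsilon)$ with the following property. If $E\subset[0,1)^{n+1}\subset\W$ and $f:E\to\He^n$ is $1$-Lipschitz, then there are sets $Z,Z',E_1,\dots,E_M\subset E$ with $E=Z\cup E_1\cup\dots\cup E_M$ such that
\begin{enumerate}
\item $\Haus^N_\infty(f(Z))<\epsilon$, and each $f|_{E_i}$ is $M$-bilipschitz;
\item $|\Pi(f(Z'))|<\epsilon$, and each $f(E_i\setminus Z')$ lies in an intrinsic $M$-bilipschitz graph over $\W$.
\end{enumerate}
\end{theorem}

The closest earlier work is that of Orponen \cite{Orponen} on \emph{Rickman rugs}, which are the bilipschitz images of the whole parabolic plane in $\He^1$. He proved that they have big pieces of intrinsic Lipschitz graphs, and that they admit corona decompositions by intrinsic bilipschitz graphs and are therefore rectifiable by them. He asked whether they have big pieces of intrinsic bilipschitz graphs \cite[Question 1]{Orponen}. They do.

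\begin{theorem}\label{thm:rug}
For every $L\ge1$ there are $M,c>0$, depending only on $n$ and $L$, with the following property. If $f:\W\to\He^n$ is $L$-bilipschitz, $w\in f(\W)$, and $r>0$, then some intrinsic $M$-bilipschitz graph $\Gamma$ satisfies
\[ \Haus^N(f(\W)\cap\Gamma\cap B(w,r))\ge cr^N. \]
\end{theorem}

Both hypotheses in \cite{Orponen}, that the map is bilipschitz and that it is defined everywhere, are real restrictions. We know of no Lipschitz extension theorem for the pair $(\W,\He^n)$. Moreover, Le Donne, Li, and Rajala \cite{LLR} showed that Lipschitz maps from snowflakes, such as the $t$-axis of $\W$, onto Ahlfors regular spaces of the same dimension need not have bilipschitz pieces of positive measure. A decomposition in the style of Jones was recently obtained by Bortz, Hyde, and Sharp \cite{BHS} for the more restrictive class of regular parabolic Lipschitz maps between parabolic spaces. The opposite problem, of covering intrinsic graphs by Lipschitz images, is the subject of \cite{CP,DFO} and is not considered here.

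For Theorem \ref{thm:tan} we use the principle behind \cite{BKV}: if disjoint balls have a finite budget $\sum r_i^N$, then a defect that produces a ball of definite relative size cannot recur at too many scales. In the target, it upgrades tangents of pieces of the image to tangents of the whole image (Lemma \ref{l:upgrade}). In the domain, a similar quantitative estimate, familiar from \cite{DS}, bounds the cubes near which $E$ has a hole (Lemma \ref{l:carleson}).

Two further ingredients are needed. The first is a substitute for the vertical derivative. Orponen observed that a rug lies close to a vertical plane wherever its horizontal lines are nearly straight, but a Lipschitz map can still fold in the vertical direction. We control folding with a Jacobian, obtained by pulling back closed forms from Rumin's complex \cite{Rumin}. We define it by extension to a half-space, a device used for Euclidean Jacobians in \cite{BN}; for pullbacks by mollified maps of Carnot groups, see \cite{KMX}. The second ingredient is a criterion for lying in an intrinsic bilipschitz graph, which adapts the convex envelope formula of Azagra, Le Gruyer, and Mudarra \cite{ALM}.

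Finally, the relation between the domain and the target matters. Example \ref{ex:target} shows that Lipschitz images of $\W$ in $\He^{n+1}$ need not have tangent subgroups anywhere.

\section{Preliminaries}\label{sec:prelim}

The integer $n\ge1$ is fixed, and all constants may depend on it. We write $A\lesssim B$ if $A\le CB$, and indicate further dependence of $C$ by subscripts. Balls are closed. We write $\Haus^s$ for Hausdorff measure and $\Haus^s_\infty$ for Hausdorff content. On $\W$, both $\Haus^N$ and $\Haus^N_\infty$ are comparable to outer Lebesgue measure.

Left translations of $\He^n$ are affine maps of $\R^{2n+1}$. The form $\theta=dt-\frac12\omega(z,dz)$ is left invariant, and $d\theta=-\omega$. A subspace of $\R^{2n}$ is \emph{isotropic} if $\omega$ vanishes on it, and \emph{Lagrangian} if it also has dimension $n$. A Lagrangian subspace is its own $\omega$-orthogonal complement. A \emph{rotation} is a map $(z,t)\mapsto(Oz,t)$ with $O$ orthogonal and preserving $\omega$. Rotations are isometric automorphisms, and they act transitively on Lagrangian subspaces.

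For a linear map $v$ on $\R^n$, let $\mu(v)=\min_{|h|=1}|vh|$. If $v$ takes values in $\R^{2n}$, then $v^y:\R^n\to\R^n$ denotes its $y$-component, so that $\mu(v^y)\le\mu(v)$.

The last coordinate $T(x,y,t)=t+\frac12x\cdot y$ of $\Pi$ satisfies
\begin{equation}\label{e:T}
T(w^{-1}w')=T(w')-T(w)-x(w)\cdot(y(w')-y(w)).
\end{equation}
Hence $\Pi(w^{-1}A)$ is the image of $\Pi(A)$ under a volume preserving affine map. It follows that
\begin{equation}\label{e:proj}
|\Pi(w^{-1}A)|=|\Pi(A)|\lesssim\Haus^N_\infty(A)\quad\text{for all }A\subset\He^n,\ w\in\He^n.
\end{equation}

A \emph{cube} $Q\subset\W$ of side $\ell(Q)=2^{-j}$ is the product of a half-open dyadic cube of side $2^{-j}$ in $\R^n$ and a half-open dyadic interval of length $4^{-j}$. Thus $|Q|=\ell(Q)^N$ and $\diam Q=\sqrt n\,\ell(Q)$. The average of a function $D$ over $Q$ is denoted by $D_Q$. Given a map $f:E\to\He^n$ and points $p,q\in E$, we always write
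\begin{equation}\label{e:incr}
q-p=(h,u)\in\R^n\times\R,\qquad f(p)^{-1}f(q)=(\zeta,\tau)=(\xi,\eta,\tau).
\end{equation}

Closed sets $X_j\subset\He^n$ converge to $Y$ in the \emph{Attouch-Wets} sense if, for every ball $B$, both $\sup_{X_j\cap B}\dist(\cdot,Y)$ and $\sup_{Y\cap B}\dist(\cdot,X_j)$ tend to zero. A map $f:[0,1]^{n+1}\to\He^n$ is in $M^{1,\beta}$ if there is a nonnegative $g\in L^\beta$ such that $d(f(p),f(q))\le d(p,q)(g(p)+g(q))$ for all $p,q$ outside a null set.

\begin{definition}[Finite packing content, cf.\ \cite{BKV}]
A bounded set $X\subset\He^n$ has \emph{finite $s$-packing content} if the sums $\sum_ir_i^s$ are uniformly bounded over all families of disjoint balls $B(w_i,r_i)$ with $w_i\in X$ and $r_i\le\diam X$.
\end{definition}

A Lipschitz map into $\He^n$ extends to the closure of its domain, and it becomes $1$-Lipschitz after a dilation. In Sections \ref{sec:jac}--\ref{sec:graphs}, the set $E\subset\W$ is nonempty and closed, and $f:E\to\He^n$ is $1$-Lipschitz.

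\section{The Jacobian of a parabolic Lipschitz map}\label{sec:jac}

This section attaches to $f$ a bounded function $D$ on $\W$, which plays the role of a derivative and passes to weak limits.

\subsection{Extensions to a half-space}
For $(p,r)\in\W\times(0,\infty)$, put $\rho(p,r)=r+\dist(p,E)$. Give $\partial_{y_i}$ and $\partial_r$ weight $1$, give $\partial_t$ weight $2$, and let $[I]$ be the total weight of a partial derivative $\partial^I$.

\begin{definition}
A smooth map $U:\W\times(0,\infty)\to\He^n$ is an \emph{admissible extension} of $f$ if there are constants $C_I$ with the following property. Whenever $q$ is a nearest point of $E$ to $p$, the components $(U^1,U^2)\in\R^{2n}\times\R$ of the map $f(q)^{-1}\cdot U$ satisfy
\begin{equation}\label{e:adm}
|\partial^IU^1(p,r)|\le C_I\rho(p,r)^{1-[I]},\qquad |\partial^IU^2(p,r)|\le C_I\rho(p,r)^{2-[I]}
\end{equation}
for all $r>0$ and all $I$, including $I=0$. The point $q$ is held fixed when differentiating.
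\end{definition}

\begin{lemma}\label{l:whitney}
The map $f$ has an admissible extension whose constants $C_I$ depend only on $n$ and $I$.
\end{lemma}

\begin{proof}
Take a Whitney decomposition of $(\W\times\R)\setminus(E\times\{0\})$ into dyadic boxes with sides $\ell_i$ in the $y$ and $r$ directions and $\ell_i^2$ in the $t$ direction. Let $(\chi_i)$ be the usual partition of unity. Its supports have bounded overlap, $|\partial^I\chi_i|\lesssim_I\ell_i^{-[I]}$, and $\rho$ is comparable to $\ell_i$ on the support of $\chi_i$. Choose $p_i\in E$ nearest to the $i$th box, and set $U=\sum_i\chi_if(p_i)$, the sum being taken in $\R^{2n+1}$.

Since left translations are affine, $f(q)^{-1}U=\sum_i\chi_i\,f(q)^{-1}f(p_i)$. If $(p,r)$ is in the support of $\chi_i$ and $q$ is nearest to $p$, then $\|f(q)^{-1}f(p_i)\|\lesssim\rho(p,r)$. This gives \eqref{e:adm}.
\end{proof}

From now on, every $f$ comes with an admissible extension having these universal constants, unless we say otherwise. The class of such pairs $(f,U)$ is invariant under translations of the domain, left translations and rotations of the target, and simultaneous dilations of $\W\times(0,\infty)$ and $\He^n$.

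Let $\cP$ be the space of constant $n$-forms $\alpha$ on $\R^{2n}$ with $\alpha\wedge\omega=0$. It is rotation invariant and contains $dy:=dy_1\wedge\dots\wedge dy_n$. For $\alpha\in\cP$, the form $\alpha\wedge\theta$ on $\He^n$ is closed and left invariant. Write $U_r=U(\cdot,r)$ and define $D_r=(v_r,J_r)$ by
\[ v_r=\partial_y(z\circ U_r),\qquad U_r^*(\alpha\wedge\theta)=J_r(\alpha)\,dy\wedge dt. \]
Thus $D_r$ is a function on $\W$ with values in $\operatorname{Hom}(\R^n,\R^{2n})\times\cP^*$. We give this space its natural Euclidean norm.

\begin{lemma}\label{l:jac}
The functions $D_r$ are uniformly bounded, and they converge weak* as $r\to0$ to a function $D=(v,J)\in L^\infty$. For every $\varphi\in C_c^\infty(\W)$,
\begin{equation}\label{e:rate}
\Big|\int\varphi\,(D_r-D)\Big|\lesssim r\int\big(|\nabla_y\varphi|+\rho(\cdot,r)|\partial_t\varphi|\big).
\end{equation}
This holds for any admissible extension, with bounds depending only on the constants $C_I$.
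\end{lemma}

\begin{proof}
Let $\partial$ be a coordinate derivative of weight $j$. By left invariance and \eqref{e:adm},
\[ |dz(\partial U)|\lesssim\rho^{1-j},\qquad|\theta(\partial U)|\lesssim\rho^{2-j}. \]
Fix a unit vector $\alpha\in\cP$. Then $U^*(\alpha\wedge\theta)$ is an $(n+1)$-form in $n+2$ variables, and the weights of these variables add up to $n+3$. The coefficient that omits a variable of weight $j$ is therefore bounded by a multiple of $\rho^{(n+2)-(n+3-j)}=\rho^{j-1}$. The coefficient that omits $r$ is $J_r(\alpha)$, so $J_r$ is bounded. Since the form is closed,
\[ \partial_rJ_r(\alpha)=\sum_{i=1}^n\partial_{y_i}A_i+\partial_tA_0,\qquad |A_1|,\dots,|A_n|\lesssim1,\quad|A_0|\lesssim\rho. \]
Similarly, $v_r$ is bounded, and $\partial_rv_r$ is the $y$-derivative of the bounded function $\partial_r(z\circ U)$. Integrating by parts gives \eqref{e:rate} with $D_{r'}$ in place of $D$, for all $0<r'<r$. The lemma follows.
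\end{proof}

The function $D$ is unchanged by left translations of the target, and a rotation acts on its values by a linear isometry. Since $\delta_s^*(\alpha\wedge\theta)=s^N\alpha\wedge\theta$, the rescaled map $\delta_{1/s}(f(p)^{-1}f(p+\delta_s\,\cdot))$, with the rescaled extension, has the function $D(p+\delta_s\,\cdot)$.

\begin{lemma}\label{l:indep}
If $E=\W$, then $v$ is the distributional derivative $\partial_y(z\circ f)$, and $J$ is the same for all admissible extensions, whatever their constants.
\end{lemma}

\begin{proof}
Here $\rho=r$, so $z\circ U_r\to z\circ f$ uniformly. This gives the first claim. Let $U$ and $U'$ be admissible, and let $\chi:\R\to[0,1]$ be smooth, periodic, and onto. Then $\chi(\log r)U+(1-\chi(\log r))U'$ is admissible. Its slices agree with those of $U$ along one sequence $r\to0$, and with those of $U'$ along another. By Lemma \ref{l:jac}, the two limits coincide.
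\end{proof}

\subsection{Stability and rigidity}

\begin{lemma}\label{l:stable}
Let $f_j:E_j\to\He^n$ be $1$-Lipschitz, with $0\in E_j$, $f_j(0)=0$, and associated functions $D^j$. Suppose that $\dist(p,E_j)\to0$ for every $p\in\W$. After passing to a subsequence, there is a $1$-Lipschitz map $g:\W\to\He^n$ such that $f_j(p_j)\to g(p)$ whenever $E_j\ni p_j\to p$, and $D^j$ converges weak* to the function $D$ associated with $g$.
\end{lemma}

\begin{proof}
The Arzel\`a-Ascoli argument gives $g$. By \eqref{e:adm}, we may also assume that the extensions $U^j$ converge locally uniformly, with all derivatives, to a map $U$. Passing to the limit in \eqref{e:adm} shows that $U$ is an admissible extension of $g$. For fixed $r$, we have $D^j_r\to D_r$ locally uniformly. For fixed $\varphi$, the right side of \eqref{e:rate} tends to zero with $r$, uniformly in $j$, because $0\in E_j$. Hence $\int\varphi D^j\to\int\varphi D$.
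\end{proof}

\begin{definition}
A \emph{model} is a pair $(v,a)$, where $v:\R^n\to\R^{2n}$ is linear, has operator norm at most $1$, and has isotropic image, and where $a\in[-1,1]$. We write $\alpha(v)=\alpha(ve_1,\dots,ve_n)$ and
\[ D[v,a]=\big(v,\ \alpha\mapsto a\,\alpha(v)\big). \]
\end{definition}

If $\mu(v)>0$, then $\im v$ is Lagrangian, so $\alpha(v)\neq0$ for a suitable rotation $\alpha$ of $dy$. In this case $D[v,a]$ determines $a$.

\begin{lemma}\label{l:rigid}
Let $g:\W\to\He^n$ be $1$-Lipschitz with $g(0)=0$, and suppose that its function $D$ is constant. Then $D=D[v,a]$ for a model $(v,a)$, with $a=0$ if $\mu(v)=0$, and
\begin{equation}\label{e:lines}
g(y+h,t)=g(y,t)\cdot(vh,0)\quad\text{for all }y,h,t.
\end{equation}
If $\mu(v)>0$, then $g(y,t)=(vy+\psi(t),at)$ for some function $\psi:\R\to\im v$.
\end{lemma}

\begin{proof}
Write $D=(v,J)$ and $g(0,t)=(\psi(t),b(t))$. By Lemma \ref{l:indep}, $z(g(y,t))=vy+\psi(t)$. Each curve $s\mapsto g(y+sh,t)$ is Lipschitz, hence horizontal, so it is determined by its starting point and its projection to $\R^{2n}$. This proves \eqref{e:lines}. It follows that $v$ has norm at most $1$ and that $(vh,0)\cdot(vh',0)=(v(h+h'),0)$. Thus $\im v$ is isotropic. Next,
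\[ g(h,0)^{-1}g(h,t)=\big(\psi(t),\,b(t)+\omega(\psi(t),vh)\big) \]
has norm at most $|t|^{1/2}$ for every $h$. Hence $\psi(t)$ is $\omega$-orthogonal to $\im v$, and
\[ g(y,t)=(vy+\psi(t),b(t)). \]

To compute $J$, let $\Psi$ be an even, smooth, compactly supported function on $\W$ with integral $1$. Set $U_r=g*(r^{-N}\Psi\circ\delta_{1/r})$, computed coordinatewise. This extension is admissible because left translations are affine, and Lemma \ref{l:indep} allows us to use it. It has the form $U_r(y,t)=(vy+\psi_r(t),b_r(t))$.

If $\mu(v)=0$, then $U_r$ is constant in a direction of $\ker v$. Thus $J=0$ and $D=D[v,0]$. If $\mu(v)>0$, then $\im v$ is Lagrangian, so $\psi$ and $\psi_r$ take values in $\im v$. Therefore $U_r^*\theta=b_r'(t)\,dt$, and $J_r(\alpha)=\alpha(v)b_r'(t)$. Moreover,
\[ g(0,t)^{-1}g(0,t')=(\psi(t')-\psi(t),\,b(t')-b(t)), \]
so $|b(t')-b(t)|\le|t'-t|$. Letting $r\to0$ gives $J(\alpha)=\alpha(v)b'(t)$. Since $J$ is constant, $b'$ equals a constant $a\in[-1,1]$.
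\end{proof}

\section{Flat cubes}\label{sec:flat}

We now show that on most cubes $f$ resembles one of the maps in Lemma \ref{l:rigid}. Recall the notation \eqref{e:incr}.

\begin{definition}[Flat cubes]
A cube $Q$ that meets $E$ is \emph{$\epsilon$-flat with model $(v,a)$} if $|D_Q-D[v,a]|\le\epsilon$ and, for all $p,q\in E$ within distance $\ell=\ell(Q)$ of $Q$,
\begin{align}
|\zeta-vh|&\le|u|^{1/2}+\epsilon\ell,\label{F1}\\
\|(\zeta,\tau)\|&\le|vh|+|u|^{1/2}+\epsilon\ell,\label{F2}\\
\mu(v)\dist(\zeta,\im v)&\le\epsilon\ell,\label{F3}\\
\mu(v)\,|\tau-au|&\le\epsilon\ell^2.\label{F4}
\end{align}
\end{definition}

\begin{definition}[Good cubes]
Let $k\ge1$ be an integer. A cube $Q$ that meets $E$ is \emph{$k$-good} if every cube $R$ with $\ell(R)=2^{-k}\ell(Q)$ and $\dist(R,Q)\le k\ell(Q)$ meets $E$ and satisfies $|D_R-D_Q|\le1/k$. A cube that meets $E$ and is not $k$-good is \emph{$k$-bad}.
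\end{definition}

\subsection{Good cubes are flat}

\begin{proposition}\label{p:flat}
The following statements hold.
\begin{enumerate}
\item For every $\epsilon>0$ there is an integer $k\ge1/\epsilon$, depending only on $n$ and $\epsilon$, such that every $k$-good cube is $\epsilon$-flat with some model.
\item Let $p\in E$ be a density point of $E$ and a Lebesgue point of $D$, with respect to parabolic balls. Then there is a model $(v_p,a_p)$ such that, for every $\epsilon>0$, all sufficiently small cubes containing $p$ are $\epsilon$-flat with this model.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider $1$-Lipschitz maps $f_j$ and cubes $Q_j$ that are $k_j$-good for $f_j$. Suppose that $k_j\to\infty$ and that the averages $D^j_{Q_j}$ converge to some $D^\infty$. We claim that there is a model such that, for each $\epsilon>0$, all but finitely many $Q_j$ are $\epsilon$-flat with this model. Statement (1) then follows by contradiction, since the averages are bounded. Statement (2) follows by taking the cubes that contain $p$: for each $k$ they are eventually $k$-good, and their averages converge to $D(p)$.

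To prove the claim, rescale and translate so that $\ell(Q_j)=1$, $0\in E_j\cap Q_j$, and $f_j(0)=0$. Goodness implies that $\dist(p,E_j)\to0$ for all $p$, and that $D^j$ converges weak* to the constant $D^\infty$. By Lemma \ref{l:stable}, every subsequence has a further subsequence that converges to a map $g$ as in Lemma \ref{l:rigid}. The model $(v,a)$ given by that lemma is determined by $D^\infty$.

The map $g$ satisfies \eqref{F1}--\eqref{F4} with $\epsilon=0$ for all pairs of points. Indeed, the first two inequalities follow from \eqref{e:lines} and the Lipschitz condition. The last two are trivial if $\mu(v)=0$, and otherwise they follow from the formula for $g$. If one of these inequalities failed for infinitely many $f_j$ with a fixed $\epsilon>0$, then passing to a limit of the offending pairs would give a contradiction.
\end{proof}

\subsection{Packing of bad cubes}

\begin{lemma}\label{l:carleson}
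For every cube $Q_0$, the $k$-bad cubes $Q\subset Q_0$ satisfy $\sum|Q|\lesssim_k|Q_0|$.
\end{lemma}

\begin{proof}
Call $R$ a neighbor of $Q$ if $\ell(R)=2^{-k}\ell(Q)$ and $\dist(R,Q)\le k\ell(Q)$. All neighbors of subcubes of $Q_0$ lie in a ball $B\supset Q_0$ with $|B|\lesssim_k|Q_0|$.

Suppose first that $Q$ meets $E$ and has a neighbor $R$ that misses $E$. Let $B_Q$ be the ball of radius $\ell(R)/4$ about the center of $R$. Each point of $B_Q$ is within distance $O_k(\ell(Q))$ of $Q$, and its distance to $E$ is comparable to $\ell(Q)$, with constants depending on $k$. The balls $B_Q$ therefore have overlap bounded in terms of $k$. So the cubes of this kind satisfy $\sum|Q|\lesssim_k\sum|B_Q|\lesssim_k|B|$.

For the other bad cubes, it suffices to apply the following standard estimate to $H=D\mathbf 1_B$:
\begin{equation}\label{e:LP}
\sum_Q\ \sum_{R\text{ neighbor of }Q}|H_R-H_Q|^2|Q|\lesssim_k\|H\|_2^2.
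\end{equation}
We recall its proof. Write $H=\sum_{i\in\mathbb Z}H^i$ as an orthogonal sum of martingale differences, where $H^i$ is constant on cubes of side $2^{-i}$ and has mean zero on cubes of side $2^{1-i}$. If $\ell(Q)=2^{-l}$, then only the terms $H^{l-j}$ with $j\ge-k$ contribute to $H_R-H_Q$. For these terms,
\[ \sum_{\ell(Q)=2^{-l}}\ \sum_R|H^{l-j}_R-H^{l-j}_Q|^2|Q|\lesssim_k2^{-j}\|H^{l-j}\|_2^2. \]
For $j\le0$, this is Jensen's inequality. For $j>0$, a term vanishes unless $Q$ and $R$ lie in different cubes of side $2^{j-l}$. In that case each lies in a boundary layer that fills a fraction $O_k(2^{-j})$ of its cube, which gives the bound. Summing over $l$ and using Minkowski's inequality in $j$ proves \eqref{e:LP}.
\end{proof}

\subsection{Degenerate models}

\begin{lemma}\label{l:degenerate}
Let $0<\lambda<1/2$, and let $Q$ be $\lambda^3$-flat with model $(v,a)$.
\begin{enumerate}
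\item If $\mu(v)\le\lambda$ or $|a|\le\lambda^2$, then $\Haus^N_\infty(f(E\cap Q))\lesssim\lambda|Q|$.
\item If $\mu(v^y)\le\lambda^2$ or $|a|\le\lambda^2$, then $|\Pi(f(E\cap Q))|\lesssim\lambda|Q|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\ell(Q)=1$. Suppose that $\mu(v)\le\lambda$. The image under $v$ of a unit cube in $\R^n$ is covered by $O(\lambda^{1-n})$ sets of diameter $\lambda$. Divide the $t$-interval of $Q$ into $O(\lambda^{-2})$ intervals of length at most $\lambda^2$. By \eqref{F2}, this splits $E\cap Q$ into $O(\lambda^{1-N})$ sets whose images have diameter $O(\lambda)$, which gives (1) in this case.

Suppose that $\mu(v)>\lambda$ and $|a|\le\lambda^2$. By \eqref{F4}, $|\tau|\le2\lambda^2$ for every pair of points in $E\cap Q$. By \eqref{F3}, the set $z(f(E\cap Q))$ lies within distance $\lambda^2$ of an $n$-plane, so it is covered by $O(\lambda^{-n})$ sets of diameter $\lambda$. The corresponding parts of $f(E\cap Q)$ have diameter $O(\lambda)$. This completes the proof of (1).

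For (2), by (1) and \eqref{e:proj} we may assume that $\mu(v)>\lambda$ and $\mu(v^y)\le\lambda^2$. Choose a unit vector $e\in\R^n$ with $|(v^y)^{\top}e|\le\lambda^2$, and fix $p\in E\cap Q$. For $q\in E\cap Q$, the orthogonal projection of $\zeta$ onto $\im v$ has the form $vh'$ with $|h'|\le\sqrt n/\lambda$. By \eqref{F3},
\[ |\eta\cdot e|\le|v^yh'\cdot e|+\lambda^2\lesssim\lambda. \]
Thus $\Pi(f(p)^{-1}f(E\cap Q))$ lies in a bounded part of a slab of width $O(\lambda)$. Now apply \eqref{e:proj}.
\end{proof}

\section{Subsets of intrinsic bilipschitz graphs}\label{sec:graphs}

The graphs that we construct are foliated by horizontal leaves which stay at comparable distances from one another, as in \cite{Orponen}. To place a set in such a graph, it is enough to assign to each point a consistent label, which names its leaf.

\begin{proposition}\label{p:graph}
Let $F\subset\He^n$ be nonempty, let $S:F\to\R$, and let $K\ge1$. Suppose that whenever $w,w'\in F$ and $\sigma:=S(w')-S(w)\ge0$, the point $w^{-1}w'=(\xi,\eta,\tau)$ satisfies
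\begin{equation}\label{e:G}
|\xi|^2\le K(|\eta|^2+\sigma),\qquad K^{-1}\sigma-K|\eta|^2\le\tau\le K(|\eta|^2+\sigma).
\end{equation}
Then there is an $M$-bilipschitz map $G$ from $\W$ onto an intrinsic $M$-Lipschitz graph over $\W$, with $M=M(n,K)$, such that $G(y(w),S(w))=w$ for all $w\in F$.
\end{proposition}

\begin{proof}
For $w\in F$, define the affine function $P_w(y)=T(w)+x(w)\cdot(y-y(w))$ on $\R^n$. By \eqref{e:T},
\[ P_{w'}(y)-P_w(y)=\tau+\xi\cdot\big(y-\tfrac12(y(w)+y(w'))\big). \]
Put $A=|y-y(w)|^2+|y-y(w')|^2$. Then $|\eta|^2\le2A$, and the last term above has absolute value at most $|\xi|^2/(2K^2)+K^2A/4$. With $\Lambda=4K^2$, condition \eqref{e:G} gives
\[ \frac{\sigma}{2K}-\Lambda A\le P_{w'}(y)-P_w(y)\le2K\sigma+\Lambda A\qquad\text{when }\sigma\ge0. \]
The function $\kappa(s)=\max\{2Ks,s/(2K)\}$ is subadditive on $\R$, and the last display says that
\[ P_{w'}(y)-P_w(y)\le\kappa(S(w')-S(w))+\Lambda A\quad\text{for all }w,w'\in F. \]
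Consequently the functions
\begin{align*}
\Phi^+(y,s)&=\inf_{w\in F}\big[P_w(y)+\Lambda|y-y(w)|^2+\kappa(s-S(w))\big],\\
\Phi^-(y,s)&=\sup_{w\in F}\big[P_w(y)-\Lambda|y-y(w)|^2-\kappa(S(w)-s)\big]
\end{align*}
satisfy $\Phi^-\le\Phi^+$. In particular, both are finite. Let $\phi_s(y)=\Phi^+(y,s)+\Lambda|y|^2$, and define
\[ \Phi(y,s)=(\conv\phi_s)(y)-\Lambda|y|^2, \]
where $\conv$ denotes the convex envelope. Since $\Phi^-(\cdot,s)+\Lambda|\cdot|^2$ is convex, $\Phi^-\le\Phi\le\Phi^+$. Hence $|\Phi(y,S(w))-P_w(y)|\le\Lambda|y-y(w)|^2$, and so
\begin{equation}\label{e:jet}
\Phi(y(w),S(w))=T(w),\qquad\nabla_y\Phi(y(w),S(w))=x(w).
\end{equation}

We record two properties of $\Phi$. First, $\phi_s$ is an infimum of quadratic polynomials with leading part $2\Lambda|y|^2$, so
\[ \phi_s(y+h)+\phi_s(y-h)-2\phi_s(y)\le4\Lambda|h|^2. \]
The convex envelope inherits this inequality, as one sees by translating all points of a convex combination by $\pm h$. A convex function with this property has a $4\Lambda$-Lipschitz gradient. Thus $\nabla_y\Phi(\cdot,s)$ is $6\Lambda$-Lipschitz. Second,
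\begin{equation}\label{e:mono}
\frac{s'-s}{2K}\le\Phi(y,s')-\Phi(y,s)\le2K(s'-s)\qquad\text{for }s\le s'.
\end{equation}
Indeed, this holds for $\Phi^+$, and the convex envelope preserves order and commutes with adding constants. The difference in \eqref{e:mono} is therefore a bounded function of $y$ with Lipschitz gradient. Taylor's formula, with a step of length $|s'-s|^{1/2}$, gives
\begin{equation}\label{e:half}
|\nabla_y\Phi(y,s')-\nabla_y\Phi(y,s)|\lesssim_K|s'-s|^{1/2}.
\end{equation}

Let $G(y,s)$ be the point with $x$-coordinate $\nabla_y\Phi(y,s)$ and with $\Pi(G(y,s))=(y,\Phi(y,s))$. By \eqref{e:mono}, $\Pi\circ G$ is a bijection of $\W$. By \eqref{e:jet}, $G(y(w),S(w))=w$ on $F$. Finally, put $w_0=G(y,s)^{-1}G(y',s')$. By \eqref{e:T},
\[ T(w_0)=\Phi(y',s')-\Phi(y',s)+O_K(|y'-y|^2). \]
So $\|\Pi(w_0)\|$ is comparable to $|y'-y|+|s'-s|^{1/2}$, with constants depending on $K$. By \eqref{e:half}, $|x(w_0)|\lesssim_K|y'-y|+|s'-s|^{1/2}$. Since $\|w_0\|$ is comparable to $|x(w_0)|+\|\Pi(w_0)\|$, the map $G$ is bilipschitz and its image is an intrinsic Lipschitz graph.
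\end{proof}

On a nondegenerate flat cube, the time coordinate is a consistent label, once it is given the correct sign.

\begin{lemma}\label{l:pair}
For $0<\lambda<1/2$ there are $\epsilon_\lambda\in(0,\lambda^3]$ and $K_\lambda\ge1$ with the following property. Let $Q$ be $\epsilon_\lambda$-flat with model $(v,a)$, where $|a|>\lambda^2$. Let $p\in E\cap Q$ and $q\in E$, and suppose that $d:=d(p,q)$ satisfies $d\le\ell(Q)<2d$.
\begin{enumerate}
\item If $\mu(v)>\lambda^2$, then $d(f(p),f(q))\ge d/K_\lambda$.
\item If $\mu(v^y)>\lambda^2$, and if $\sigma\ge0$ satisfies $|\sigma-\sgn(a)u|\le\epsilon_\lambda d^2$, then \eqref{e:G} holds with $K=K_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\epsilon=\epsilon_\lambda$. In case (1), \eqref{F1} and \eqref{F4} give
\[ \lambda^2|h|\le|\zeta|+|u|^{1/2}+2\epsilon d,\qquad\lambda^2|u|\le|\tau|+4\epsilon\lambda^{-2}d^2. \]
Hence $d^2\lesssim_\lambda|\zeta|^2+|\tau|+\epsilon d^2$, and the last term can be absorbed if $\epsilon$ is small.

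In case (2), the $y$-component of \eqref{F1} gives $\lambda^2|h|\le|\eta|+|u|^{1/2}+2\epsilon d$. Also $|u|\le\sigma+\epsilon d^2$. For small $\epsilon$ we obtain $d^2\le C_\lambda(|\eta|^2+\sigma)$. Since $|\xi|^2\le d^2$ and $|\tau|\le d^2$, the upper bounds in \eqref{e:G} follow. By \eqref{F4},
\[ \tau\ge|a|\sigma-5\epsilon\lambda^{-2}d^2\ge\lambda^2\sigma-5\epsilon\lambda^{-2}C_\lambda(|\eta|^2+\sigma)\ge\tfrac12\lambda^2\sigma-|\eta|^2, \]
again provided that $\epsilon$ is small.
\end{proof}

\section{Rectifiability and tangents}

In this section we prove Theorems \ref{thm:rect} and \ref{thm:tan}. We first decompose the map into pieces, and then use finite packing content to pass from the pieces to the whole image.

\subsection{Decomposition of Lipschitz maps}
Call $p\in E$ \emph{regular} if it satisfies the hypotheses of Proposition \ref{p:flat}(2) and, in addition, $\mu(v_p)>0$ and $a_p\ne0$.

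\begin{proof}[Proof of Theorem \ref{thm:rect}]
We may assume that $E$ is closed and that $f$ is $1$-Lipschitz. Let $Z$ be the set of points of $E$ that are not regular. The points to which Proposition \ref{p:flat}(2) does not apply form a null set, so their image is $\Haus^N$-null. Now fix a unit cube and $0<\lambda<1/2$. The other points of $Z$ in this cube are covered by subcubes to which Lemma \ref{l:degenerate}(1) applies. The maximal such subcubes are disjoint, so the image of these points has content $O(\lambda)$. Letting $\lambda\to0$ shows that $\Haus^N(f(Z))=0$.

Fix a countable dense set of rotations. For each regular $p$, some rotation in this set makes $v_p^y$ invertible. We can therefore divide the regular points into countably many sets $E'$, each of which has the following properties after $f$ is composed with a rotation. There are $\lambda\in(0,1/2)$, a positive number $\epsilon\le\min\{\epsilon_\lambda,\lambda^2/(8\sqrt n)\}$, an $n\times n$ matrix $B$, a sign $s$, and $r>0$ such that $\diam E'\le r/2$ and, for all $p\in E'$,
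\begin{itemize}
\item $\mu(v_p^y)>\lambda^2$, $sa_p>\lambda^2$, and $\|v_p^y-B\|\le\epsilon$;
\item every cube containing $p$ of side at most $r$ is $\epsilon$-flat with model $(v_p,a_p)$.
\end{itemize}
By Lemma \ref{l:pair}, $f$ is bilipschitz on $E'$, and the label $S(f(y,t))=st$ satisfies \eqref{e:G} on $f(E')$. Let $G$ be the map given by Proposition \ref{p:graph}.

For $p,q\in E'$, inequality \eqref{F1} gives $|\eta-Bh|\le3\epsilon|h|+2|u|^{1/2}$. The right side is a metric on $\W$. By McShane's theorem, applied to each coordinate, the function $p\mapsto y(f(p))-B\,y(p)$ extends from $E'$ to a map $H:\W\to\R^n$ with
\[ |H(q)-H(p)|\le\sqrt n\,(3\epsilon|h|+2|u|^{1/2}). \]
We have $\mu(B)\ge\lambda^2-\epsilon>3\sqrt n\,\epsilon$. By the contraction principle, the maps $y\mapsto By+H(y,t)$ are uniformly bilipschitz bijections of $\R^n$. Thus $\Theta(y,t)=(By+H(y,t),st)$ is a bilipschitz bijection of $\W$, and $G\circ\Theta$ is the required extension of $f|_{E'}$.

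The last assertion of the theorem follows, because intrinsic bilipschitz graphs are LI rectifiable by definition.
\end{proof}

A \emph{vertical subgroup} of codimension $k$ is a set $V\times\R$, where $V\subset\R^{2n}$ is a subspace of codimension $k$. Taking $k=1$ in the next statement answers the question from \cite{DFO} in every $\He^n$. Only the isotropic case is new.

\begin{corollary}\label{cor:all}
Let $\V\subset\He^n$ be a vertical subgroup of codimension $1\le k\le n$, let $E\subset\V$, and let $f:E\to\He^n$ be Lipschitz. Then $\Haus^{2n+2-k}$-almost all of $f(E)$ is covered by countably many intrinsic Lipschitz graphs of codimension $k$, in the sense of \cite{FSSC,Vittone}.
\end{corollary}

\begin{proof}
If $V$ is isotropic, then $k=n$, the group $\V$ is a rotated copy of $\W$, and Theorem \ref{thm:rect} applies. Otherwise $\V$ is a Carnot group. We may assume that $E$ is closed and use Pansu's theorem and the area formula on measurable sets \cite{Magnani}. They show that, apart from a set with null image, $E$ is a countable union of compact sets on which $f$ is bilipschitz and has an injective differential. The image of such a differential is a vertical subgroup of codimension $k$. So the image of each piece has finite measure, and at almost every point it has positive lower density and an approximate tangent that is a vertical subgroup of codimension $k$. These properties imply $\He$-rectifiability by \cite{MSSC}, which is equivalent to the stated covering property by \cite[Corollary 7.4]{Vittone}.
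\end{proof}

\subsection{Sets with finite packing content}
The following lemma is a form of the principle from \cite{BKV} that finite packing content rules out expansive subsets. We include a short proof.

\begin{lemma}\label{l:upgrade}
Let $X\subset\He^n$ have finite $s$-packing content, and let $F\subset X$. Then for $\Haus^s$-a.e.\ $w\in F$,
\[ \dist(w',F)=o(d(w,w'))\quad\text{as }w'\to w\text{ in }X. \]
\end{lemma}

\begin{proof}
Consider the balls $B(w',r')$ with $w'\in X$ and $r'=\dist(w',F)/10>0$. By the basic covering theorem \cite[Theorem 1.2]{Heinonen}, there is a disjoint subfamily $B(w_i,r_i)$ such that each ball $B(w',r')$ meets some $B(w_i,r_i)$ with $r_i\ge r'/2$. By hypothesis, $\sum_ir_i^s<\infty$.

Fix $\epsilon>0$. Suppose that $w\in F$ and $w'\in X$ satisfy $\dist(w',F)\ge\epsilon d(w,w')>0$, and choose $i$ as above. Then $d(w',w_i)\le3r_i$, so $d(w,w_i)\le(3+20/\epsilon)r_i$. Also $10r_i\le10r'+3r_i$, so $r_i\le d(w,w')$. If such points $w'$ accumulate at $w$, then $w$ lies in infinitely many of the balls $B(w_i,(3+20/\epsilon)r_i)$. The set of points with this property is $\Haus^s$-null, because $\sum_ir_i^s<\infty$. Let $\epsilon\to0$ along a sequence.
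\end{proof}

\begin{theorem}\label{t:tan-general}
Let $X\subset\He^n$ be compact and LI rectifiable, with finite $N$-packing content. For $\Haus^N$-a.e.\ $w\in X$, the sets $\delta_{1/r}(w^{-1}X)$ converge as $r\to0$ to a rotated copy of $\W$.
\end{theorem}

\begin{proof}
Since $X$ is closed, almost all of it is covered by countably many sets $f(E)\subset X$ with $E$ closed and $f$ Lipschitz. Fix one of them; after a dilation, $f$ is $1$-Lipschitz. By the proof of Theorem \ref{thm:rect}, it suffices to consider a set $E'\subset E$ of regular points on which $f$ is bilipschitz, and a point $w=f(p)$, with $p\in E'$, at which Lemma \ref{l:upgrade} holds for $F=f(E')$. Let $\V=(\im v_p)\times\R$, which is a rotated copy of $\W$.

As $q\to p$ in $E'$, inequality \eqref{F3} and the bilipschitz property give
\[ \dist(w^{-1}f(q),\V)=\dist(\zeta,\im v_p)=o(d(p,q))=o(d(w,f(q))). \]
By Lemma \ref{l:upgrade}, it follows that $\dist(w^{-1}w',\V)=o(d(w,w'))$ as $w'\to w$ in $X$. This is one half of the convergence.

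For the other half, let $r_j\to0$. Since $p$ is a density point of $E$, a subsequence of the maps $\delta_{1/r_j}(w^{-1}f(p+\delta_{r_j}\,\cdot))$ converges as in Lemma \ref{l:stable} to a map $g$. Since $p$ is a Lebesgue point of $D$, the function associated with $g$ is the constant $D[v_p,a_p]$. By Lemma \ref{l:rigid}, $g(y,t)=(v_py+\psi(t),a_pt)$ with $\psi(t)\in\im v_p$. Thus $g(\W)=\V$. Along the subsequence, the distance to $\delta_{1/r_j}(w^{-1}X)$ therefore tends to zero at every point of $\V$, and hence uniformly on bounded subsets of $\V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tan}]
We check that $X=f(E)$ satisfies the hypotheses of Theorem \ref{t:tan-general}. Suppose first that $f$ is $1$-Lipschitz. If the balls $B(f(p_i),r_i)$ are disjoint and $r_i\le\diam X$, then $d(p_i,p_j)>\max\{r_i,r_j\}$ for $i\ne j$. The balls $B(p_i,r_i/2)$ in $\W$ are then disjoint and lie in a fixed bounded set. This bounds $\sum_ir_i^N$.

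Now let $f\in M^{1,\beta}$, with the function $g$ from the definition. Let $R\subset E$ be a box whose $y$-sides have lengths in $[r,2r]$ and whose $t$-side has length in $[r^2,2r^2]$, for some $r>0$. Haj{\l}asz's embedding theorem for exponents larger than the dimension \cite{Hajlasz}, applied on $R$ to the functions $d(f(\cdot),w)$, gives $\diam f(R)\lesssim_\beta|R|^{1/N-1/\beta}\|g\|_{L^\beta(R)}$. By Young's inequality,
\begin{equation}\label{e:morrey}
(\diam f(R))^N\lesssim_\beta\int_R(1+g^\beta).
\end{equation}
Covering a null set by closed cubes with disjoint interiors and small total measure, we see that $f$ maps null sets to $\Haus^N$-null sets. Outside a null set, $f$ is Lipschitz on each set $\{g\le j\}$. So $X$ is LI rectifiable.

As in \cite{BKV}, we finish by showing that the finite measure $\nu=f_*((1+g^\beta)\,dy\,dt)$ is lower regular. Let $p\in E$ and $0<s\le\diam X$. For $0<r\le1$, let $R_r$ be the intersection of $E$ with $p+[-r,r]^n\times[-r^2,r^2]$, so that $R_1=E$. By continuity, there is an $r$ with $\max_{R_r}d(f(\cdot),f(p))=s/2$. Then \eqref{e:morrey} gives $\nu(B(f(p),s))\gtrsim_\beta s^N$. Summing over disjoint balls shows that $X$ has finite $N$-packing content.
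\end{proof}

\section{Big pieces of intrinsic bilipschitz graphs}

Here we prove Theorems \ref{thm:quant} and \ref{thm:rug}. We separate points at bad scales by a randomized form of the coding argument of Jones \cite{Jones}. An additional difficulty is that the sign of $a$ can change at a bad cube, so that the time coordinate is no longer a consistent label. We correct this by reversing time inside such cubes.

Fix $0<\lambda<1/2$. Choose $\epsilon\le\epsilon_\lambda$ with $3(n+1)\epsilon<\lambda^{2n+2}$, and let $k\ge1/\epsilon$ be given by Proposition \ref{p:flat}(1). For every $k$-good cube $Q$, fix a model $(v(Q),a(Q))$ with which it is $\epsilon$-flat. Given a cube $Q_0$, define
\begin{align*}
\Delta&=\bigcup\{Q\subset Q_0:Q\text{ is $k$-good},\ \min\{\mu(v(Q)),|a(Q)|\}\le\lambda^2\},\\
\Delta'&=\bigcup\{Q\subset Q_0:Q\text{ is $k$-good},\ \min\{\mu(v(Q)^y),|a(Q)|\}\le\lambda^2\}.
\end{align*}
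Note that $\Delta\subset\Delta'$.

\begin{proposition}\label{p:pieces}
There is $M=M(n,\lambda)$ such that, for every $1$-Lipschitz map $f$ on a closed set $E\subset\W$ and every cube $Q_0$, we can write $E\cap Q_0=Z_0\cup E_1\cup\dots\cup E_M$, where
\begin{enumerate}
\item $|Z_0|\le\lambda|Q_0|$;
\item $f$ is $M$-bilipschitz on each $E_i\setminus\Delta$;
\item each $f(E_i\setminus\Delta')$ lies in an intrinsic $M$-bilipschitz graph over $\W$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\ell(Q_0)=1$. Let $\cB$ consist of $Q_0$ and its $k$-bad subcubes. By Lemma \ref{l:carleson}, $\sum_{Q\in\cB}|Q|\lesssim_\lambda1$.

\emph{Step 1: separating points at bad scales.} Let $\gamma$ be a negative power of $2$ with $\gamma<1/(2\sqrt n)$ and $6\gamma^2\le\epsilon$. Let $Z_1$ be the set of points that lie in some $Q\in\cB$ and are within distance $\gamma\ell(Q)$ of the complement of $Q$. Then $|Z_1|\lesssim_\lambda\gamma$. We fix $\gamma=\gamma(n,\lambda)$ so small that $|Z_1|\le\lambda/3$.

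A \emph{conflict} is a pair of distinct cubes $R,R'$ such that, for some $Q\in\cB$,
\[ R\subset Q,\qquad\ell(R)=\ell(R')=\gamma^2\ell(Q),\qquad\dist(R,R')\le\ell(Q)/\gamma. \]
The sum of $|R|+|R'|$ over all conflicts is $O_\lambda(1)$. Let $Z_2$ be the set of points that lie in more than $m$ cubes of $\cB$, or that lie in $R\cup R'$ for more than $m$ conflicts. By Chebyshev's inequality, we can fix $m=m(n,\lambda)$ with $|Z_2|\le\lambda/3$.

For each conflict, independently and with equal probabilities, choose one of its two cubes and delete it. Each point of $(E\cap Q_0)\setminus(Z_1\cup Z_2)$ survives with probability at least $2^{-m}$. Perform $M_0$ independent trials, where $(1-2^{-m})^{M_0}\le\lambda/3$. By Fubini's theorem, there is an outcome for which the set $Z_3$ of those points that survive no trial has measure at most $\lambda/3$. Put $Z_0=E\cap Q_0\cap(Z_1\cup Z_2\cup Z_3)$. Divide the rest of $E\cap Q_0$ into $M_0$ classes, according to the first trial that a point survives.

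Let $p\ne q$ lie in the same class, and put $d=d(p,q)$. No cube $Q\in\cB$ containing $p$ can satisfy $\gamma\ell(Q)\le d\le\ell(Q)/\gamma$, because the cubes of side $\gamma^2\ell(Q)$ containing $p$ and $q$ would then form a conflict. The same is true for $q$. So each $Q\in\cB$ containing $p$ or $q$ is either
\begin{equation}\label{e:dich}
\text{\emph{large}: }\gamma\ell(Q)>d,\qquad\text{or \emph{small}: }\ell(Q)<\gamma d.
\end{equation}
Since $p,q\notin Z_1$, a large cube contains both points. The cube $Q_0$ is large, because $\gamma d<1$.

Let $Q_{pq}$ be the cube containing $p$ with $d\le\ell(Q_{pq})<2d$. It is contained in $Q_0$, and it is neither large nor small, so it is $k$-good. If $p\notin\Delta$, then Lemma \ref{l:pair}(1) gives $d(f(p),f(q))\ge d/K_\lambda$. This proves (2) for each class, and hence for any subdivision of the classes.

\emph{Step 2: signs.} Let $p\in(E\cap Q_0)\setminus(Z_0\cup\Delta')$. List the cubes of $\cB$ that contain $p$ as
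\[ Q_0=Q^0(p)\supsetneq Q^1(p)\supsetneq\dots\supsetneq Q^{i(p)}(p),\qquad i(p)<m. \]
Suppose that a cube $Q\subset Q_0$ and its child $Q'$ both contain $p$ and are both $k$-good. Since $D_{Q'}$ is a mean of averages $D_R$ appearing in the definition of a good cube, $|D_{Q'}-D_Q|\le\epsilon$. The models $(v,a)$ and $(v',a')$ of $Q$ and $Q'$ therefore satisfy
\[ \|v-v'\|\le3\epsilon,\qquad|a\det v^y-a'\det(v')^y|\le3\epsilon. \]
It follows that $|a-a'|\,|\det v^y|\le3(n+1)\epsilon$. As $p\notin\Delta'$, we have $|\det v^y|>\lambda^{2n}$ and $|a|>\lambda^2$. By the choice of $\epsilon$, the numbers $a$ and $a'$ have the same sign.

Hence, for $0\le j\le i(p)$, the sign of $a(Q)$ is the same for all cubes $Q\ni p$ that are strictly contained in $Q^j(p)$ and, if $j<i(p)$, strictly contain $Q^{j+1}(p)$. Call this sign $s_j(p)$. Set $s_j(p)=1$ if there is no such cube, if $i(p)<j<m$, or if $p\in\Delta'$. Subdivide each class according to the vector $(s_0(p),\dots,s_{m-1}(p))$. This gives at most $2^mM_0$ sets $E_i$.

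\emph{Step 3: labels.} Fix one of the sets $E_i\setminus\Delta'$, and let $s_0,\dots,s_{m-1}$ be its signs. For $p$ in this set, let $t_j(p)$ be the time coordinate of the center of $Q^j(p)$ if $j\le i(p)$, and let $t_j(p)=t(p)$ if $j>i(p)$. Since $f$ is injective on this set, we may define
\[ S(f(p))=\sum_{j=0}^{m-1}s_j\,\big(t_{j+1}(p)-t_j(p)\big). \]

Let $p\ne q$ be points of the set, and let $Q^0,\dots,Q^l$ be their common large cubes in \eqref{e:dich}. The terms with $j<l$ are the same for $p$ and $q$, and $t_l(p)=t_l(q)$. The remaining cubes in the list for $p$ are small and have distinct sides, so
\[ \sum_{j>l}|t_j(p)-t(p)|\le\tfrac43\gamma^2d^2, \]
and likewise for $q$. Each $t_j$ occurs at most twice in the sum defining $S$. Replacing $t_j$ by $t$ for $j>l$, we obtain
\[ \big|S(f(q))-S(f(p))-s_l\,(t(q)-t(p))\big|\le6\gamma^2d^2\le\epsilon d^2. \]
The cube $Q_{pq}$ is strictly contained in $Q^l$ and strictly contains all small cubes in the list for $p$. Thus $s_l=\sgn a(Q_{pq})$. If $S(f(q))\ge S(f(p))$, then Lemma \ref{l:pair}(2) gives \eqref{e:G} with $K=K_\lambda$. Now Proposition \ref{p:graph} proves (3).
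\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Extend $f$ to $\overline E$, apply Proposition \ref{p:pieces} with $Q_0=[0,1)^{n+1}$, and intersect the resulting sets with $E$. Put $Z=E\cap(Z_0\cup\Delta)$ and $Z'=E\cap\Delta'$. We have $\Haus^N_\infty(f(Z_0))\lesssim|Z_0|\le\lambda$. Applying Lemma \ref{l:degenerate} to the maximal cubes in the unions defining $\Delta$ and $\Delta'$, we get
\[ \Haus^N_\infty(f(Z))\lesssim\lambda,\qquad|\Pi(f(Z'))|\lesssim\lambda. \]
It remains to take $\lambda$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rug}]
After dilating the domain and replacing $L$ by $L^2$, we may assume that $L^{-1}d(p,q)\le d(f(p),f(q))\le d(p,q)$. Then $\Haus^N_\infty(f(Q))\gtrsim L^{-N}|Q|$ for every cube $Q$. By Lemma \ref{l:degenerate}(1), there is $\lambda_0=\lambda_0(n,L)\in(0,1/2)$ such that the model of any $\lambda_0^3$-flat cube satisfies $\mu(v)>\lambda_0$ and $|a|>\lambda_0^2$. Put $\epsilon_0=\lambda_0^{n+2}/2$.

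The ball $B(f^{-1}(w),r)$ in $\W$ contains a cube of side comparable to $r$. By Proposition \ref{p:flat}(1) and Lemma \ref{l:carleson}, this cube has an $\epsilon_0$-flat subcube $Q_0$ with $\ell(Q_0)\gtrsim_Lr$. Let $(v,a)$ be its model. After a rotation, $\im v=\{x=0\}$, and hence $|a\det v^y|>2\epsilon_0$. Thus the function $j=J(dy)$ satisfies $|j_{Q_0}|\ge\epsilon_0$. By Lemma \ref{l:jac}, $|j|\le C_0$ for some $C_0=C_0(n)\ge1$.

Apply Proposition \ref{p:pieces} to $Q_0$ with $\lambda=\epsilon_0/(4C_0)$. Every cube $Q$ in the union defining $\Delta'$ satisfies $|j_Q|\le\lambda^2+\lambda^3\le\epsilon_0/2$. Summing over the maximal ones gives
\[ \epsilon_0|Q_0|\le\Big|\int_{Q_0}j\Big|\le\frac{\epsilon_0}2|Q_0|+C_0|Q_0\setminus\Delta'|. \]
Therefore $|Q_0\setminus\Delta'|\ge2\lambda|Q_0|$, and some $E_i\setminus\Delta'$ has measure at least $\lambda|Q_0|/M$. Its image lies in $B(w,r)$ and in an intrinsic $M$-bilipschitz graph, and it has $\Haus^N$ measure at least $c(n,L)r^N$.
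\end{proof}

\section{Related Examples}

We close with two examples that mark the limits of the results. Let
\[ \psi(t)=\sum_{j\ge1}b^{-j/2}\sin(b^jt) \]
with $b$ large. This Weierstrass function is $\frac12$-H\"older, and its oscillation on every interval of length $s\le1$ is at least a fixed multiple of $s^{1/2}$; see \cite[Example 11.3]{Falconer}. Consequently, every locally uniform limit $\tilde\psi$ of the functions $r^{-1}(\psi(t_0+r^2\,\cdot)-\psi(t_0))$ as $r\to0$ is nonconstant and $\frac12$-H\"older on $\R$. In particular, it is not additive.

The first example shows that the shear in Lemma \ref{l:rigid} cannot be removed by blowing up.

\begin{example}\label{ex:shear}
The map $f(y,t)=(y+\psi(t)e_1,t)$ is a bilipschitz bijection of $\W\subset\He^n$. At every point, its blow-ups have the form $(y,t)\mapsto(y+\tilde\psi(t)e_1,t)$, and none of them is a homomorphism. Thus $f$ is nowhere differentiable in the sense of Pansu.
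\end{example}

The second example shows that the target in Theorem \ref{thm:tan} cannot be enlarged. The proof breaks down where we used that an $n$-dimensional isotropic subspace is its own $\omega$-orthogonal complement.

\begin{example}\label{ex:target}
Define $f:\W\to\He^{n+1}$ by $f(y,t)=(0,(y,\psi(t)),t)$. This is a bilipschitz embedding into the abelian subgroup $\{x=0\}$ of $\He^{n+1}$. Every tangent of $f(\W)$ has the form
\[ \{(0,(y,\tilde\psi(t)),t):(y,t)\in\W\}. \]
Since $\tilde\psi$ is not additive, no tangent at any point is a subgroup.
\end{example}

\begin{thebibliography}{MSSC10}

\bibitem[ALM18]{ALM} D. Azagra, E. Le Gruyer, and C. Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. 274 (2018).

\bibitem[BKV26]{BKV} M. Badger, J. Krandel, and V. Vellis, \emph{Tangents to Lipschitz and Sobolev images}, arXiv:2601.22473.

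\bibitem[BHS26]{BHS} S. Bortz, M. Hyde, and M. Sharp, \emph{Big pieces of regular parabolic (bi-)Lipschitz images is equivalent to parabolic uniform rectifiability}, arXiv:2608.23250.

\bibitem[BN11]{BN} H. Brezis and H.-M. Nguyen, \emph{The Jacobian determinant revisited}, Invent. Math. 185 (2011).

\bibitem[CP06]{CP} D. R. Cole and S. D. Pauls, \emph{$C^1$ hypersurfaces of the Heisenberg group are $N$-rectifiable}, Houston J. Math. 32 (2006).

\bibitem[DS93]{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, American Mathematical Society, 1993.

\bibitem[DFO22]{DFO} D. Di Donato, K. F\"assler, and T. Orponen, \emph{Metric rectifiability of $\He$-regular surfaces with H\"older continuous horizontal normal}, Int. Math. Res. Not. IMRN (2022); arXiv:1906.10215.

\bibitem[Fal03]{Falconer} K. Falconer, \emph{Fractal geometry}, second edition, Wiley, 2003.

\bibitem[FSSC06]{FSSC} B. Franchi, R. Serapioni, and F. Serra Cassano, \emph{Intrinsic Lipschitz graphs in Heisenberg groups}, J. Nonlinear Convex Anal. 7 (2006).

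\bibitem[Haj96]{Hajlasz} P. Haj{\l}asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. 5 (1996).

\bibitem[Hei01]{Heinonen} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem[Jon88]{Jones} P. W. Jones, \emph{Lipschitz and bi-Lipschitz functions}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KMX20]{KMX} B. Kleiner, S. M\"uller, and X. Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, preprint, 2020.

\bibitem[LLR17]{LLR} E. Le Donne, S. Li, and T. Rajala, \emph{Ahlfors-regular distances on the Heisenberg group without biLipschitz pieces}, Proc. Lond. Math. Soc. 115 (2017).

\bibitem[Mag01]{Magnani} V. Magnani, \emph{Differentiability and area formula on stratified Lie groups}, Houston J. Math. 27 (2001).

\bibitem[MSSC10]{MSSC} P. Mattila, R. Serapioni, and F. Serra Cassano, \emph{Characterizations of intrinsic rectifiability in Heisenberg groups}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010).

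\bibitem[Orp20]{Orponen} T. Orponen, \emph{Rickman rugs and intrinsic bilipschitz graphs}, arXiv:2011.08168.

\bibitem[Pan89]{Pansu} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[Pau04]{Pauls} S. D. Pauls, \emph{A notion of rectifiability modeled on Carnot groups}, Indiana Univ. Math. J. 53 (2004).

\bibitem[Rum94]{Rumin} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994).

\bibitem[Sch09]{Schul} R. Schul, \emph{Bi-Lipschitz decomposition of Lipschitz functions into a metric space}, Rev. Mat. Iberoam. 25 (2009).

\bibitem[Vit22]{Vittone} D. Vittone, \emph{Lipschitz graphs and currents in Heisenberg groups}, Forum Math. Sigma 10 (2022); arXiv:2007.14286.

\end{thebibliography}

\end{document}
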